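# A short proof of the covering theorem for singular measures, with the optimal Lipschitz constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short, self-contained proof that a singular measure on $\mathbb R^n$ can be covered, after a rotation, by Lipschitz slabs in the coordinate directions with arbitrarily small total width. The proof uses a greedy selection of chains in a finite set and one computation with the heat equation. It also gives a covering of every Lebesgue null set. We correct the Lipschitz constant in the original statement and show that the corrected constant is optimal.

## 1. Introduction

Let $n\ge2$. We write $|\cdot|$, $|\cdot|_1$, $|\cdot|_\infty$ for the Euclidean, $\ell^1$ and $\ell^\infty$ norms, and $\hat x_j\in\mathbb R^{n-1}$ for the point $x\in\mathbb R^n$ with its $j$th coordinate deleted. The *slab* of *width* $\varepsilon>0$ around $f:\mathbb R^{n-1}\to\mathbb R$ in direction $e_j$ is
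$$I^j_\varepsilon(f)=\{x\in\mathbb R^n:\ |x_j-f(\hat x_j)|<\varepsilon\}.$$
We call it an *$L$-slab* if $f$ is $L$-Lipschitz in each variable, that is, $|f(w)-f(w')|\le L|w-w'|_1$.

**Theorem 1.**

**(a)** *Let $\mu$ be a finite Borel measure on $\mathbb R^n$ that is singular with respect to Lebesgue measure. Then almost every rotation $\rho\in SO(n)$ has the following property. For every $\delta>0$ there are countably many $1$-slabs, of total width at most $\delta$, that cover $\rho_\sharp\mu$-almost every point.*

**(b)** *For every $L>1$ and $\delta>0$, every Lebesgue null set in $\mathbb R^n$ is covered by countably many $L$-slabs of total width at most $\delta$.*

**(c)** *Let $\|\cdot\|$ be a norm on $\mathbb R^{n-1}$, invariant under sign changes of the coordinates, such that $\|e\|<|e|_1$ for some $e$. If the functions $f$ are required to be $1$-Lipschitz for $\|\cdot\|$, then the property in (a) fails for every rotation when $\mu$ is surface measure on the unit sphere.*

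### Relation to the original statement

Part (a) is Marchese's covering theorem [Ma, Theorem 1.1], with "$1$-Lipschitz" understood for the $\ell^1$ norm on $\mathbb R^{n-1}$. For $n=2$ this makes no difference.

For $n\ge3$ the change is necessary: **with the Euclidean norm, which is the one used in [Ma], the statement is false.** Part (a) gives Euclidean Lipschitz constant $\sqrt{n-1}$. Part (c), applied to multiples of the Euclidean norm, shows that no smaller constant is possible.

The error is the assertion in [Ma, §2.3] that vectors interior to different cones $\{x_j\ge|x|/\sqrt2\}$ are linearly independent. For $n\ge3$ the vectors $ne_j-(1,\dots,1)$ are interior to these cones and sum to zero. By (a) and (c), the statement holds for a sign-invariant norm exactly when that norm dominates $|\cdot|_1$. In this sense (a) is its strongest true form.

### Previous work

Alberti, Csörnyei and Preiss [ACP] obtained the covering of null sets in the plane, using chains and antichains. A result for null sets in all dimensions was announced by Csörnyei and Jones [J]. I know of no written proof of it.

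Marchese's argument for measures rests on three results:

- the structure theorem of De Philippis and Rindler for $\mathcal A$-free measures [DR];
- the theory of the decomposability bundle and its relation to normal currents [AM];
- Rainwater's lemma [R].

A compactness argument for curves and Mirsky's theorem [Mi] then produce the slabs. New proofs of the structure theorem were given by Arroyo-Rabasa and Aussedat [AA] and, for first-order operators, by Gennaioli and Rindler [GR]; see also [DGPR]. They replace only the first of these ingredients.

Gáspár [G] recently covered null sets by "generalized strips" of small total width. These are built from the corner sets of convex polyhedral functions rather than from Lipschitz graphs.

### What is new

The proof below uses none of the three results above and no compactness argument for curves. It works directly with finite sets of grid points and smooth vector fields. Its only prerequisites are basic measure theory and the heat equation on the torus. Part (b), a statement of the kind announced in [J], comes with no extra work. The correction (c) also appears to be new.

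The simplification comes from Lemma 2, which bounds the *minimum* of the sizes of several divergence-free fields. The higher integrability in [GR, Theorem 1.9] requires values in a convex cone that avoids the wave cone. That hypothesis fails here, because at a given point all but one of our fields may vanish. A geometric mean removes the need for it, so we can use the fields produced by a greedy selection, with no localization or blow-up.

Several ideas are borrowed. Heat-flow monotonicity of geometric means comes from [CLL] and [BCT]. Using a divergence constraint to control a logarithmic gradient along the heat flow is an idea of [GR]. Cone orders on a grid come from [ACP], and the random rotation comes from [Ma].

## 2. An inequality for divergence-free fields

Fix $0<\kappa<1$ and a finite set $\Theta$ of unit vectors such that every unit vector is within distance $\kappa/2$ of $\Theta$. For $\theta\in\Theta$ consider the closed convex cone
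$$C_\theta=\{v\in\mathbb R^n:\ \theta\cdot v\ge\kappa|v|\}.$$
The constants $p,K,K_1,K_2$ below depend only on $n,\kappa,\Theta$. Let $\mathbb T^n=\mathbb R^n/\mathbb Z^n$.

**Lemma 2.** *There is $p>1$ such that all smooth divergence-free fields $X_\theta:\mathbb T^n\to C_\theta$, $\theta\in\Theta$, satisfy*
$$\Big\|\min_\theta|X_\theta|\Big\|_{L^p}\le\frac4\kappa\,\max_\theta\|X_\theta\|_{L^1}.$$

*Proof.* By replacing $X_\theta$ with $X_\theta+\epsilon\theta$ and letting $\epsilon\downarrow0$, we may assume $\theta\cdot X_\theta>0$. Let each field evolve by the heat equation. At time $t$ it is an average of translates of the initial field, so it remains divergence-free with values in $C_\theta\setminus\{0\}$. As $t\to\infty$ it converges uniformly to its mean.

Put $e_0=0$ and define
$$u_{\theta i}=\Big(\theta+\frac\kappa2e_i\Big)\cdot X_\theta\qquad(\theta\in\Theta,\ 0\le i\le n).$$
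These are $N=(n+1)\#\Theta$ positive solutions of the heat equation, and
$$\frac\kappa2|X_\theta|\le u_{\theta i}\le2|X_\theta|,\qquad \frac\kappa2X_\theta=\sum_{i=1}^n(u_{\theta i}-u_{\theta0})\,e_i.\tag{1}$$
Let $G=\prod_{\theta,i}u_{\theta i}^{1/N}$ be their geometric mean, and set
$$a_{\theta i}=\nabla\log u_{\theta i},\qquad a=\nabla\log G=\frac1N\sum_{\theta,i}a_{\theta i},\qquad D=\Big(\sum_{\theta,i}|a_{\theta i}-a|^2\Big)^{1/2}.$$
Averaging the identities $(\partial_t-\Delta)\log u_{\theta i}=|a_{\theta i}|^2$ gives
$$(\partial_t-\Delta)\log G=|a|^2+D^2/N.$$
Since $\int G^p\Delta\log G=-p\int G^p|a|^2$, it follows that
$$\frac d{dt}\int_{\mathbb T^n}G^p=p\int_{\mathbb T^n}G^p\Big(\frac{D^2}N-(p-1)|a|^2\Big).\tag{2}$$

We now bound $D$ from below. At a point where $a\ne0$, choose $\theta\in\Theta$ within $\kappa/2$ of $a/|a|$. Then $a\cdot X_\theta\ge\frac\kappa2|a||X_\theta|$. Using $\operatorname{div}X_\theta=0$ and (1), we get
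$$
\begin{aligned}
\frac{\kappa^2}4|a||X_\theta|
&\le\frac\kappa2\big(a\cdot X_\theta-\operatorname{div}X_\theta\big)\\
&=\sum_{i=1}^ne_i\cdot\big[u_{\theta i}(a-a_{\theta i})-u_{\theta0}(a-a_{\theta0})\big]
\ \le\ 4n\,|X_\theta|\,D.
\end{aligned}
$$
Thus $D\ge c|a|$ everywhere, with $c=\kappa^2/(16n)$.

Take $p=1+c^2/N$. By (2), $\|G(t)\|_{L^p}$ is nondecreasing in $t$. With (1), this gives for the initial fields
$$\frac\kappa2\Big\|\min_\theta|X_\theta|\Big\|_{L^p}\le\|G(0)\|_{L^p}\le\lim_{t\to\infty}\|G(t)\|_{L^p}=\prod_{\theta,i}\Big(\int u_{\theta i}\Big)^{1/N}\le2\max_\theta\|X_\theta\|_{L^1}.\qquad\square$$

## 3. Covering null sets

Each $\theta\in\Theta$ defines a partial order on $\mathbb R^n$, in which $x\le_\theta y$ means $y-x\in C_\theta$. A *$\theta$-chain* is a set in which any two points are comparable. A *$\theta$-antichain* is a set in which no two distinct points are comparable, that is,
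$$|\theta\cdot(x-y)|<\kappa|x-y|\quad\text{for all distinct }x,y\text{ in the set}.\tag{3}$$
An *antichain* is a $\theta$-antichain for some $\theta\in\Theta$. Put $\alpha=1-1/p>0$.

**Lemma 3.** *Let $1/h$ be a positive integer, let $S\subset h\mathbb Z^n\cap[0,1)^n$ be nonempty, and write $V(S)=h^n\#S$. Then $S$ is a union of at most $KV(S)^\alpha/h$ antichains.*

*Proof.* **Selecting chains.** Let $\ell\ge1$ be an integer, to be chosen below. For each $\theta$, choose a maximal family $\mathcal F_\theta$ of pairwise disjoint $\ell$-element $\theta$-chains in $S$. Then $\#\mathcal F_\theta\le\#S/\ell$.

The points of $S$ not used by $\mathcal F_\theta$ contain no $\ell$-element $\theta$-chain. Repeatedly removing the set of minimal elements therefore splits them into at most $\ell-1$ antichains. (This is Mirsky's argument.)

Let $U$ be the set of points used by $\mathcal F_\theta$ for every $\theta$. Then $S\setminus U$ is a union of at most $(\ell-1)\#\Theta$ antichains. We shall show that $U$ is small.

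**Turning chains into fields.** Since the cone $C_\theta$ has nonempty interior, we can fix $z_\theta\in\mathbb Z^n\setminus\{0\}$ with $z_\theta+[-1,1]^n\subset C_\theta$. To each chain $x_1\le_\theta\dots\le_\theta x_\ell$ in $\mathcal F_\theta$, associate the polygonal path $\gamma$ with vertices
$$x_1,\ \dots,\ x_\ell,\ x_1+z_\theta,$$
parametrized by arc length. Its velocity lies in $C_\theta$, so its length is between $1$ and $|z_\theta|/\kappa$. Its projection to $\mathbb T^n$ is a closed curve.

By periodizing a bump function, choose a smooth $\mathbb Z^n$-periodic $\varphi\ge0$ with $\varphi\ge1$ on $[-2h,2h]^n$ and $\int_{\mathbb T^n}\varphi\le(5h)^n$. Summing over the paths associated with $\mathcal F_\theta$, define
$$X_\theta(x)=\sum_\gamma\int\varphi(x-\gamma(s))\,\gamma'(s)\,ds.$$
This is a smooth field on $\mathbb T^n$ with values in $C_\theta$. Because the curves are closed,
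$$\operatorname{div}X_\theta(x)=-\sum_\gamma\int\frac d{ds}\,\varphi(x-\gamma(s))\,ds=0.$$
Moreover,
$$\|X_\theta\|_{L^1}\le\frac{\#S}\ell\,(5h)^n\,\frac{|z_\theta|}\kappa\le\frac{K_1V(S)}\ell.$$

Let $y\in U$ and $\theta\in\Theta$. One of the paths of $\mathcal F_\theta$ passes through $y$, and it spends time at least $h$ within distance $h$ of $y$. Hence $|X_\theta|\ge\theta\cdot X_\theta\ge\kappa h$ on the cube $y+[0,h]^n$. So $\min_\theta|X_\theta|\ge\kappa h$ on a set of measure $V(U)$, and Lemma 2 gives
$$V(U)^{1/p}\le\frac{K_2V(S)}{\ell h},\qquad K_2=\frac{4K_1}{\kappa^2}.$$

**Iterating.** Choose $\ell=\lceil2K_2V(S)^\alpha/h\rceil$. Then $V(U)\le V(S)/2$, and $S\setminus U$ is a union of at most $2K_2\#\Theta\,V(S)^\alpha/h$ antichains. Repeat the construction with $U$ in place of $S$, and continue until no points remain. The lemma follows with $K=2K_2\#\Theta\sum_{m\ge0}2^{-m\alpha}$. $\square$

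A *strip* of direction $\theta\in\Theta$ and width $h$ is a set $A+[0,h]^n$, where $A$ is a finite nonempty $\theta$-antichain.

**Proposition 4.** *Every Lebesgue null set $E\subset\mathbb R^n$ is covered by countably many strips of arbitrarily small total width.*

*Proof.* Translates of strips are strips, and the conclusion is preserved under countable unions. So we may assume $E\subset[0,1]^n$.

A finite union of closed dyadic cubes in $[0,1]^n$ has the form $S+[0,h]^n$, with $S$ and $h$ as in Lemma 3. If its volume is $V$, that lemma covers it by strips of total width at most $KV^\alpha$.

Given $\epsilon>0$, cover $E$ by a sequence of closed dyadic cubes in $[0,1]^n$ whose volumes sum to at most $\epsilon$. The tails of this series tend to zero. We can therefore cut the sequence into consecutive finite blocks, indexed by $m\ge0$, so that block $m$ has volume at most $2^{-m}\epsilon$. Covering each block separately gives total width at most $K\epsilon^\alpha/(1-2^{-\alpha})$. $\square$

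**Remark.** By (3), a $\theta$-antichain lies on a graph over $\theta^\perp$ with Euclidean Lipschitz constant at most $\kappa/\sqrt{1-\kappa^2}$. So Proposition 4 gives a second way to correct the original statement. One may keep the Euclidean constant $1$, or any positive constant, by allowing a larger finite set of directions.

## 4. Proof of Theorem 1(a) and (b)

For $L\ge1$ and a unit vector $\xi$, put
$$g_L(\xi)=\max_j\big(|\xi_j|-L^{-1}|\hat\xi_j|_\infty\big).$$

**Lemma 5.** *Let $P$ be a strip of direction $\theta$ and width $h$, and let $\rho$ be a rotation with $g_L(\rho\theta)\ge2\kappa$. Then $\rho P$ lies in an $L$-slab of width $2nLh$.*

*Proof.* Write $P=A+[0,h]^n$ and $\xi=\rho\theta$, and let $j$ attain the maximum in $g_L(\xi)$. If a vector $v$ satisfies $|v_j|>L|\hat v_j|_1$, then
$$|\xi\cdot v|\ge|\xi_j||v_j|-|\hat\xi_j|_\infty|\hat v_j|_1\ge2\kappa|v_j|\ge\kappa|v|.$$
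By (3), no such $v$ is a difference of two points of $\rho A$. Therefore the function
$$f(w)=\min_{y\in\rho A}\big(y_j+L|w-\hat y_j|_1\big),$$
which is $L$-Lipschitz for $|\cdot|_1$, satisfies $f(\hat y_j)=y_j$ for all $y\in\rho A$.

Every $x\in\rho P$ is within Euclidean distance $\sqrt n\,h$ of some $y\in\rho A$. Hence $|x_j-f(\hat x_j)|\le L|x-y|_1\le nLh$. $\square$

**Proof of (b).** Every unit vector satisfies $g_L(\xi)\ge(1-L^{-1})/\sqrt n$. Apply Proposition 4 with $2\kappa=(1-L^{-1})/\sqrt n$, and then Lemma 5 with $\rho$ the identity. $\square$

**Proof of (a).** Let $E$ be a Borel set of Lebesgue measure zero that carries $\mu$. The function $g_1$ is positive outside the hyperplanes $\xi_i=\pm\xi_j$, $i\ne j$. So for each $k\ge1$ we can choose $\kappa_k\in(0,1)$ such that $\{g_1<2\kappa_k\}$ has normalized spherical measure at most $2^{-k}$.

By Proposition 4 with $\kappa=\kappa_k$, cover $E$ by a sequence $\mathcal P_k$ of strips of total width at most $2^{-k}$. For $x\in E$, let $\theta_k(x)$ be the direction of the first strip of $\mathcal P_k$ that contains $x$. This is a Borel function of $x$.

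Give $SO(n)$ its Haar probability measure. For fixed $x$, the vector $\rho\theta_k(x)$ is uniformly distributed on the sphere. Hence
$$B_k=\{(x,\rho)\in E\times SO(n):\ g_1(\rho\theta_k(x))<2\kappa_k\}$$
has product measure at most $2^{-k}\mu(E)$. By Borel–Cantelli and Fubini, almost every $\rho$ has the following property: for $\mu$-almost every $x$, we have $(x,\rho)\notin B_k$ for all large $k$.

Fix such a $\rho$. Given $\delta>0$, choose $m$ with $2n\,2^{-m}\le\delta$. For each $k>m$, apply Lemma 5 with $L=1$ to every strip of $\mathcal P_k$ whose direction $\theta$ satisfies $g_1(\rho\theta)\ge2\kappa_k$. The resulting $1$-slabs cover $\rho x$ for $\mu$-almost every $x$. Their total width is at most $2n\sum_{k>m}2^{-k}\le\delta$. $\square$

## 5. Proof of Theorem 1(c)

Let $\mu$ be surface measure on the unit sphere $\mathbb S^{n-1}$. It is finite, singular and rotation invariant, so the rotation plays no role. By sign invariance and scaling, choose $e\in\mathbb R^{n-1}$ with nonpositive coordinates, $|e|=1$ and $\|e\|<|e|_1$.

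Put $\psi(w)=\sqrt{1-|w|^2}$ and $q=n^{-1/2}(1,\dots,1)\in\mathbb R^{n-1}$. Then $\nabla\psi(q)=-(1,\dots,1)$, so $\partial_e\psi(q)=|e|_1$. Hence there are $b>0$ and an open ball $B\ni q$ on which $\psi$ is Lipschitz and $\partial_e\psi\ge\|e\|+b$. The set
$$\Omega=\{x\in\mathbb S^{n-1}:\ x_j>0\text{ and }\hat x_j\in B\text{ for every }j\}$$
is relatively open and contains $n^{-1/2}(1,\dots,1)\in\mathbb R^n$. Thus $\mu(\Omega)>0$.

Let $f$ be $1$-Lipschitz for $\|\cdot\|$. Along each chord of $B$ in direction $e$, the function $\psi-f$ increases at rate at least $b$. So the set
$$W=\{w\in B:\ |\psi(w)-f(w)|<\varepsilon\}$$
meets each such chord in length at most $2\varepsilon/b$. For every $j$, the set $\Omega\cap I^j_\varepsilon(f)$ lies in the graph $\{x:\ x_j=\psi(\hat x_j),\ \hat x_j\in W\}$. Fubini's theorem and the Lipschitz bound on $\psi$ give
$$\mu\big(\Omega\cap I^j_\varepsilon(f)\big)\le M\varepsilon,$$
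with $M$ independent of $j$, $f$ and $\varepsilon$. Every countable family of such slabs that covers $\mu$-almost every point therefore has total width at least $\mu(\Omega)/M>0$. $\square$
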